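\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\disc}{\mathrm{disc}}
\newcommand{\herdisc}{\mathrm{herdisc}}
\newcommand{\detlb}{\mathrm{detlb}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title{Discrepancy rounding with arbitrary $0/1$ hard constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study cost-preserving rounding in which the hard constraints define an arbitrary $0/1$ polytope $P$. Given $x\in P$ and a matrix $A$, we find in deterministic polynomial time a vertex $y$ of no larger cost with $\|A(x-y)\|_\infty=O(\max_g\sum_j|g_j|\,\|A_{*j}\|_2)$, where $g$ ranges over the edges of $P$. The dependence on this parameter is optimal. In particular, the Koml\'os bound holds under any matroid constraint.

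We also extend the determinant bound and, existentially, Banaszczyk's theorem to this setting. These results go beyond the partition and totally unimodular constraints treated by Cherniavskii, Kupavskii, Moiseev and Shekhovtsov. As applications, we obtain the optimal additive error $O(\sqrt t)$ for min-cost degree-bounded matroid bases, and a rounding theorem for unsplittable flows with a matroid constraint.
\end{abstract}

\section{Introduction}

The discrepancy of a matrix $A\in\R^{m\times n}$ is
\[
\disc(A):=\min_{\chi\in\{-1,1\}^n}\|A\chi\|_\infty .
\]
Since the work of Lov\'asz, Spencer and Vesztergombi~\cite{LSV}, upper bounds on it have been used to round solutions of linear programs. Guo, Fang and Lu recently proved the Koml\'os conjecture, that $\disc(A)=O(1)$ when all columns have Euclidean norm at most $1$~\cite{GFL1}, and then made the bound algorithmic~\cite{GFL2}.

An approximation algorithm usually asks for more. The cost must not grow, and certain constraints must hold exactly. Cherniavskii, Kupavskii, Moiseev and Shekhovtsov~\cite[Theorem~2]{CKMS} achieve both when the hard constraints prescribe the sum of the variables on each part of a partition. Their error is
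\[
\max_{Q\in\mathcal Q(A)}\disc(Q)+\frac2n\max_{i,j}|A_{ij}|,
\]
where $\mathcal Q(A)$ consists of the matrices whose columns are the differences of at most $m$ disjoint pairs of columns of $A$. They also treat totally unimodular blocks. The method needs exchanges that can be carried out independently of one another. This already fails for spanning trees, where one exchange can make another infeasible.

In this paper the hard constraints are given by any \emph{$0/1$ polytope} $P$, that is, the convex hull of a subset of $\{0,1\}^n$. An \emph{edge vector} of $P$ is the difference of two adjacent vertices. Put
\[
\ell(P,A):=\max_{g}\sum_{j\in[n]}|g_j|\,\|A_{*j}\|_2 ,
\]
where $g$ ranges over the edge vectors. Our main result is the following.

\begin{theorem}\label{th:main}
Let $P\subseteq\R^n$ be a $0/1$ polytope, $A\in\R^{m\times n}$ and $c\in\R^n$. For every $x\in P$ one can find, in deterministic polynomial time, a vertex $y$ of $P$ with
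\[
\la c,y-x\ra\le0,\qquad \|A(x-y)\|_\infty\le O(1)\cdot\ell(P,A).
\]
Moreover, $x$ is a convex combination of vertices that satisfy the second inequality.
\end{theorem}

The bound cannot be improved beyond the constant. If $P$ is the segment from $0$ to $\one$, $x$ is its midpoint and $A$ is a nonnegative row, then both vertices have error $\ell(P,A)/2$.

The edge vectors of a matroid base polytope have the form $e_i-e_j$~\cite{GGMS}. Hence, for every matroid, the error is at most a constant times the largest Euclidean norm of a column.

\subsection{Notation}
As in~\cite{CKMS}, $\|A\|_2:=\max_j\|A_{*j}\|_2$, and $\log$ is the binary logarithm. Let $\herdisc(A)$ be the largest discrepancy of a column submatrix of $A$. Let $\detlb(A)$ be the maximum of $|\det B|^{1/k}$ over all $k\ge1$ and all $k\times k$ submatrices $B$. We use the inequality $\detlb(A)\le2\,\herdisc(A)$ from~\cite{LSV}.

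We assume $\dim P\ge1$, and define two further maxima over edge vectors:
\[
L(P):=\max_g\|g\|_1,\qquad \lambda(P,A):=\max_g\|Ag\|_2 .
\]
Thus $\lambda(P,A)\le\ell(P,A)\le L(P)\|A\|_2$. For $y\in P$, let $F_y$ be the smallest face containing $y$, let $E_y$ be the linear space parallel to $F_y$, and let $V_y:=\{j:0<y_j<1\}$. In algorithmic statements the input is rational and $P$ is given by a linear optimization oracle.

\subsection{Our results}
\begin{itemize}
\item \textbf{The Koml\'os bound with hard constraints.} Theorem~\ref{th:main} gives error $O(L(P)\|A\|_2)$, with no dependence on $m$ or $n$.

\item \textbf{A determinant bound.} For every $0/1$ polytope we also obtain error
\[
O(\log(2+m))\cdot\min\{\lambda(P,A),\ L(P)\,\herdisc(A)\}.
\]
The second term is tight in $L(P)$ and $m$ simultaneously. It was obtained in~\cite{CKMS}, by a randomized algorithm, for partitions and totally unimodular blocks.

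\item \textbf{A subgaussian bound.} There is a random vertex $y$ for which $A(y-x)$ is subgaussian with parameter $O(\sqrt{L(P)}\,\lambda(P,A))$. This extends Banaszczyk's theorem for symmetric convex bodies to all matroids.

\item \textbf{Degree-bounded bases and flows.} If every element of a matroid lies in at most $t$ degree constraints, we find a basis of cost at most the LP value with additive violation $O(\sqrt t)$. We also extend the bounded-hop flow theorem of~\cite{CKMS} to any matroid on the paths.
\end{itemize}

We do not know whether $\ell$ can be replaced by $\lambda$ in Theorem~\ref{th:main}. Nor do we know whether the reduction of~\cite{CKMS} to $\mathcal Q(A)$ holds for all matroids with a constant loss. We prove both statements up to a factor $O(\log(2+m))$.

\subsection{Related discrepancy work}
Rounding under totally unimodular hard constraints was studied by Doerr~\cite{Doerr}. After the proof of the Koml\'os conjecture, Akbas and Sra~\cite[Appendix~A]{AS1} gave an unbiased rounding with exact partition quotas and explicitly left arbitrary matroids open. Ercan~\cite[Section~5]{Ercan} handled strongly base-orderable matroids and totally unimodular systems, with a Gaussian comparison for the error. These results also rest on independent exchanges.

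For general matroids, Bansal and Nagarajan~\cite{BN} and Bansal~\cite{Bansal} run a walk inside the base polytope. They use the fact that tight matroid constraints take up at most half of the dimensions. Lemma~\ref{lem:faces} below is the analogue for any $0/1$ polytope. We combine it with a variant of the algorithm of Guo, Fang and Lu~\cite{GFL2}, which builds on Bansal and Jiang~\cite{BJ} and on Guillen and Kobzar~\cite{GK}. For the cube, much better constants than ours are known~\cite{Li,AS2}.

\subsection{Structure of the paper}
Section~\ref{sec:results} contains the three rounding bounds, and Section~\ref{sec:appl} the applications. Section~\ref{sec:concl} lists open problems and disproves the two-block conjecture of~\cite{CKMS}. Bit complexity is treated in Appendix~\ref{app:time}.

\section{Discrepancy results}\label{sec:results}

In each of the three proofs we move $x$ to smaller and smaller faces without increasing a potential. We begin with the tools for this.

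\subsection{Faces, costs and descent}

\begin{lemma}\label{lem:faces}
For every $y\in P$, the space $E_y$ has a basis of edge vectors of $F_y$, and $V_y$ is the union of their supports. In particular, $|V_y|\le L(P)\dim E_y$.
\end{lemma}

\begin{proof}
The edges of $F_y$ at any one vertex span $E_y$. If $y_j\in\{0,1\}$, then coordinate $j$ is constant on $F_y$ by minimality. Conversely, a coordinate that is constant on $F_y$ equals $0$ or $1$. So $j\in V_y$ exactly when some vector of the basis is nonzero at $j$.
\end{proof}

The next lemma lets us ignore the cost. It is due to Swamy, Traub, Vargas Koch and Zenklusen~\cite{STVZ}, following Linhares and Swamy~\cite{LS}; see also~\cite{BZ}. We include the short proof.

\begin{lemma}\label{lem:cost}
Fix a norm on $\R^m$. Suppose that for every $z\in P$ there is a vertex $y$ of $F_z$ with $\|A(y-z)\|\le\beta$. Then for all $x\in P$ and $c\in\R^n$ there is a vertex $y$ with $\la c,y-x\ra\le0$ and $\|A(y-x)\|\le2\beta$.
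\end{lemma}

\begin{proof}
Let $z$ minimize $\la c,z\ra$ over $\{z\in P:\|A(z-x)\|\le\beta\}$, and round $z$ to $y$. For small $\varepsilon>0$, both $z+2\varepsilon(z-y)$ and $z+2\varepsilon(x-z)$ lie in $P$. Hence so does their midpoint $z'=z+\varepsilon(x-y)$. The vector $A(z'-x)=(1-\varepsilon)A(z-x)+\varepsilon A(z-y)$ has norm at most $\beta$. Optimality of $z$ gives $\la c,x-y\ra\ge0$, and the triangle inequality gives the error bound.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $y\in P$ be a point that is not a vertex, let $E'\subseteq E_y$ be a subspace, and let $N\ge1$. Let $\Phi$ take values in $[0,\infty]$ on $F_y$, with $\Phi(y)\le N$. Suppose that for every $z\in y+E'$ in the relative interior of $F_y$ with $\Phi(z)\le\Phi(y)$, we are given $h\in E'$ such that $\varphi(t):=\Phi(z+th)$ is smooth on $[-1/N,1/N]$ and satisfies
\[
\varphi''(0)\le-1/N,\qquad |\varphi'''|\le N
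\]
there. Then at most $3N^6+1$ steps lead to a point $y'\in y+E'$ on the relative boundary of $F_y$ with $\Phi(y')\le\Phi(y)$.
\end{lemma}

\begin{proof}
Choose the sign of $h$ so that $\varphi'(0)\le0$. Move to $z+th$, where $t\le N^{-2}$ is as large as $F_y$ allows. By Taylor's formula,
\[
\varphi(t)\le\varphi(0)-\frac{t^2}{2N}+\frac{Nt^3}{6}\le\varphi(0)-\frac{t^2}{3N}.
\]
A step that does not reach the boundary therefore lowers $\Phi$ by at least $1/(3N^5)$.
\end{proof}

\subsection{The Koml\'os bound with hard constraints}

We first prove a normalized form of Theorem~\ref{th:main}. The pruning of rows, the Gram matrix and the trace counts in the proof come from~\cite{GFL2}. We replace the top-eigenvalue potential used there by a rational function. We also arrange that, for a parameter $K$, the error is $O(K)$ while only an $O(1/K)$ fraction of the dimensions is used. This linear trade-off is what removes every assumption on $P$.

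\begin{theorem}\label{th:komlos}
Let $L\ge L(P)$ be an integer, and let $\|A\|_2\le1$. For every $x\in P$ one can find, in polynomial time, a vertex $y$ of $F_x$ with $\|A(x-y)\|_\infty\le256L$.
\end{theorem}

\begin{proof}
Put $K:=64L$. Let $a_1,\dots,a_{2m}$ be the rows of $A$ and their negatives, so that $|a_{ij}|\le1$ and $\sum_ia_{ij}^2\le2$. It suffices to achieve $\la a_i,y-x\ra\le4K$ for all $i$. We start from $y=x$ and work in rounds, each of which moves $y$ to a proper face of $F_y$.

\paragraph{Pruning.}
Row $i$ keeps a set $T_i$ of coordinates, initially its support. Let $b_i$ be $a_i$ with the entries outside $T_i$ set to zero, and put
\[
p_i:=(b_{ij}^2)_{j\in[n]},\qquad q_i:=\sum_jp_{ij}.
\]
The row also has a \emph{slack} $S_i$, initially $2K$. When $y$ moves by a vector $u$, we subtract $\la b_i,u\ra$ from $S_i$.

At the start and after each round we \emph{prune} every row. First we delete from $T_i$ all coordinates outside $V_y$. Then, as long as possible, we delete a coordinate with $p_{ij}>q_i/K$, updating $q_i$ each time. Afterwards
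\begin{equation}\label{eq:spread}
p_{ij}\le q_i/K\qquad\text{for all }i,j.
\end{equation}
Suppose the second rule deletes an entry $a$ at a moment when $q_i=q$. Then $q<Ka^2\le K$, and
\[
\sqrt q-\sqrt{q-a^2}\ge\frac{a^2}{2\sqrt q}>\frac{|a|}{2\sqrt K}.
\]
Since $q_i$ never grows, the absolute values of all such entries in one row sum to at most $2K$. Coordinates deleted by the first rule never move again. Hence, at all times,
\[
\la a_i,y-x\ra\le(2K-S_i)+2K,
\]
and it is enough to keep all slacks positive.

\paragraph{The potential.}
Call row $i$ \emph{large} if $q_i>K$, and \emph{medium} if $0<q_i\le K$. During a round the sets $T_i$ are fixed, and we move in
\[
E':=\{h\in E_y:\la b_i,h\ra=0\text{ for all large }i\}.
\]
Thus a large row has $S_i=2K$, and the slack of a row with $q_i=0$ no longer changes. For a medium row define
\[
G_i:=\sum_jp_{ij}\bigl(1+y_j(1-y_j)\bigr)\in\bigl[q_i,\tfrac54q_i\bigr],
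\qquad w_i:=\frac{K^4G_i}{S_i^6}.
\]
Consider the $n\times n$ matrices
\[
W:=\sum_{i\text{ medium}}w_ip_ip_i^{\top},\qquad
M:=W+\frac18\sum_{i\text{ large}}\diag(p_i).
\]
Both are positive semidefinite and entrywise nonnegative, and $M-W\preceq\frac14I$. If all medium rows have positive slack and $M\prec I$, put
\[
\Phi:=\one^{\top}(I-M)^{-1}\one+\sum_jy_j(1-y_j).
\]
Otherwise put $\Phi:=\infty$. We maintain $\Phi\le2n$, which keeps the slacks positive.

By Cauchy--Schwarz, $p_ip_i^{\top}\preceq q_i\diag(p_i)$. So a medium row with $S_i=2K$ satisfies
\begin{equation}\label{eq:fresh}
w_ip_ip_i^{\top}\preceq\frac{K^4\cdot\frac54K^2}{(2K)^6}\,\diag(p_i)\preceq\frac18\diag(p_i).
\end{equation}
After the first pruning we therefore have $M\preceq\frac14I$ and $\Phi\le\frac43n+\frac14n\le2n$.

Later prunings do not increase $\Phi$. Indeed, first update the vectors $p_i$ while keeping the old row types. This lowers $M$ entrywise, so it lowers the spectral radius of $M$ and the sum $\sum_{k\ge0}\one^{\top}M^k\one=\one^{\top}(I-M)^{-1}\one$. Then update the types. A row that turns from large to medium has $S_i=2K$. By~\eqref{eq:fresh}, this step lowers $M$, and hence $(I-M)^{-1}$, in the semidefinite order.

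\paragraph{A direction of negative curvature.}
Let $z\in y+E'$ be a point in the relative interior of $F_y$ with $\Phi(z)\le2n$. We evaluate everything at $z$, and write $V:=V_y$ and $s:=|V|$. Sums over $i$ involving $w_i$ or $\alpha_i$ run over medium rows. Since $W\preceq I$,
\begin{equation}\label{eq:mass}
\sum_iw_iq_i^2=\one_V^{\top}W\one_V\le s.
\end{equation}
Let primes denote derivatives along a direction $h\in\R^V$, and put
\[
\gamma_i:=\frac{G_i'}{G_i},\qquad
\sigma_i:=\frac{\la b_i,h\ra}{S_i},\qquad
\delta_i:=\frac2{G_i}\sum_jp_{ij}h_j^2 .
\]
Then
\begin{equation}\label{eq:ratio}
\frac{w_i(z+th)}{w_i(z)}=\frac{1+t\gamma_i-t^2\delta_i/2}{(1-t\sigma_i)^6},
\end{equation}
so $w_i'/w_i=\gamma_i+6\sigma_i$ and $w_i''/w_i=-\delta_i+12\gamma_i\sigma_i+42\sigma_i^2$.

Let $R:=(I-M)^{-1}$, $v:=R\one$ and $\alpha_i:=w_i\la p_i,v\ra^2$. Let $C$ be the matrix with columns $\sqrt{w_i}\,p_i$, so that $W=CC^{\top}$. We have $M'v=C\zeta$, where
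\[
\zeta_i:=\sqrt{w_i}\,\la p_i,v\ra(\gamma_i+6\sigma_i)
\]
depends linearly on $h$. From $R''=RM''R+2RM'RM'R$ we get
\begin{equation}\label{eq:second}
(\one^{\top}R\one)''=\sum_i\alpha_i\bigl(-\delta_i+12\gamma_i\sigma_i+42\sigma_i^2\bigr)+2\zeta^{\top}C^{\top}RC\zeta .
\end{equation}
We now impose four groups of homogeneous linear conditions on $h$.

\begin{enumerate}
\item We require $\la b_i,h\ra=0$ for all large rows. Since $\sum_iq_i\le2s$, there are at most $2s/K$ of them.

\item Call a medium row \emph{critical} if $G_i>S_i^2/K$. We require $\sigma_i=0$ for all critical rows. Such a row has $w_iq_i^2\ge\frac{16}{25}K^4(G_i/S_i^2)^3>K/2$. By~\eqref{eq:mass}, there are at most $2s/K$ of them.

\item By~\eqref{eq:spread} and~\eqref{eq:mass}, $\tr\,W=\sum_iw_i\|p_i\|_2^2\le s/K$. So there is a subspace of codimension at most $4s/K$ on which $u^{\top}Wu\le\frac14\|u\|_2^2$. On it,
\[
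u^{\top}(I-M)u\ge\tfrac12\|u\|_2^2\ge2u^{\top}Wu .
\]
Hence $R^{1/2}WR^{1/2}$ has at most $4s/K$ eigenvalues above $\frac12$. The matrix $C^{\top}RC$ has the same nonzero eigenvalues. Thus at most $4s/K$ conditions on $h$ ensure that
\[
2\zeta^{\top}C^{\top}RC\zeta\le\|\zeta\|_2^2=\sum_i\alpha_i(\gamma_i+6\sigma_i)^2 .
\]

\item Consider the positive semidefinite forms
\[
\mathcal U(h):=13\sum_i\alpha_i\gamma_i^2+90\sum_{i\text{ not critical}}\alpha_i\sigma_i^2,
\qquad \mathcal D(h):=\sum_i\alpha_i\delta_i .
\]
The form $\mathcal D$ is diagonal. For $h=e_j$ we have $\delta_i=2p_{ij}/G_i$, and~\eqref{eq:spread} gives $\gamma_i^2\le p_{ij}^2/G_i^2\le\delta_i/(2K)$. If $i$ is not critical, then also $\sigma_i^2=p_{ij}/S_i^2\le\delta_i/(2K)$. Therefore $\mathcal U(e_j)\le\frac{52}K\mathcal D(e_j)$.

Coordinates with $\mathcal D(e_j)=0$ occur in neither form. Rescale the others so that $\mathcal D$ is the identity. Then $\mathcal U$ has trace at most $52s/K$, so at most $52s/K$ conditions ensure $\mathcal U(h)\le\mathcal D(h)$.
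\end{enumerate}

The total number of conditions is at most $60s/K<s/L$. By Lemma~\ref{lem:faces}, $\dim E_y\ge s/L$, so some unit vector $h\in E_y$ satisfies all of them. It lies in $E'$. For this $h$, equation~\eqref{eq:second} gives
\[
(\one^{\top}R\one)''\le\sum_i\alpha_i\bigl(-\delta_i+\gamma_i^2+24\gamma_i\sigma_i+78\sigma_i^2\bigr)
\le\mathcal U(h)-\mathcal D(h)\le0 .
\]
The second term of $\Phi$ contributes $-2$, and so $\Phi''\le-2$.

\paragraph{Completing the round.}
For any $h$ with $\|h\|_2\le1$ we have $|\gamma_i|\le1$ and $\delta_i\le2$. By~\eqref{eq:mass}, also $|\sigma_i|\le\sqrt{q_i}/S_i\le n^{1/6}$. The matrix $R$ is entrywise nonnegative, so its operator norm is at most $\tr\,R\le\one^{\top}R\one\le2n$.

Let $t$ be complex with $|t|\le\varepsilon/n^2$, where $\varepsilon$ is a small absolute constant. The ratios~\eqref{eq:ratio} then differ from $1$ by at most $1/(4n)$. Since $CC^{\top}\preceq I$, the matrix $M$ changes by at most $1/(4n)$ in operator norm. Hence the formula for $\Phi(z+th)$ is analytic and $O(n^2)$ on this disc, and for real $t$ the slacks stay positive and $M\prec I$. By Cauchy's estimates, the third derivative is $O(n^8)$ on the disc of half the radius.

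So Lemma~\ref{lem:descent} applies with $N=O(n^8)$. It moves $y$ to a proper face of $F_y$ without increasing $\Phi$. After at most $n$ rounds $y$ is a vertex, and all slacks are positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\ell\ge\ell(P,A)$ be positive. Set to zero the columns of coordinates that are constant on $P$. Every other coordinate occurs in an edge vector, so now $\|A\|_2\le\ell$. Replace coordinate $j$ by
\[
k_j:=\max\bigl\{1,\lceil n\|A_{*j}\|_2/\ell\rceil\bigr\}\le n
\]
identical copies, each with column $A_{*j}/k_j$. This gives a $0/1$ polytope that is affinely isomorphic to $P$, and it does not change the errors. The new columns have norm at most $\ell/n$. An edge vector $g$ becomes a vector with
\[
\sum_j|g_j|k_j\le\sum_j|g_j|\bigl(n\|A_{*j}\|_2/\ell+1\bigr)\le2n
\]
nonzero entries. Theorem~\ref{th:komlos} with $L=2n$ therefore rounds any $z\in P$ to a vertex of $F_z$ with error at most $256\cdot2n\cdot\ell/n=512\ell$. By Lemma~\ref{lem:cost}, we can preserve the cost with error $1024\ell$.

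Finally, suppose that $x$ is not in the convex hull of the vertices with error at most $1024\ell$. Then some $c$ has $\la c,y-x\ra>0$ for all these vertices, contrary to what we have just proved.
\end{proof}

\subsection{Determinant bound}

Let $\Delta(P,A)$ be the maximum of $\detlb([Ag^1,\dots,Ag^k])$ over all linearly independent edge vectors $g^1,\dots,g^k$ of $P$. For the cube, the next theorem follows from Jiang and Reis~\cite{JR}, who sharpened a result of Matou\v sek~\cite{Mat}.

\begin{theorem}\label{th:det}
For all $x\in P$ and $c\in\R^n$ one can find, in deterministic polynomial time, a vertex $y$ with
\[
\la c,y-x\ra\le0,\qquad\|A(x-y)\|_\infty\le O(\log(2+m))\cdot\Delta(P,A).
\]
\end{theorem}

\begin{proof}
Scale $A$ so that $\Delta(P,A)\le1$, and put $p:=\lceil\log(2m)\rceil$. By Lemma~\ref{lem:cost}, it suffices to find a vertex of $F_x$ with error at most $8p$. Replacing $x$ by a vertex of $\{z\in F_x:Az=Ax\}$, we may assume $\dim E_x\le m$.

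Let $a_i$ be the rows of $A$, and put
\[
f(u):=(1+u^2/p^2)^p,\qquad \Psi(y):=\sum_{i\in[m]}f(\la a_i,y-x\ra).
\]
The polynomial $f$ is a product of $2p$ complex linear factors, each with logarithmic derivative at most $1/p$ in modulus on $\R$. Hence $|f^{(k)}|\le2^kf$.

We work in phases. A phase that starts at a point $y$ with $\dim E_y=d$ ends when the dimension is at most $d/2$. Choose a set $J$ of $d$ coordinates such that $h\mapsto h_J$ is injective on $E_y$. During the phase we use the potential
\[
\Phi(z):=\ln\Psi(z)+\frac{13}d\sum_{j\in J}z_j(1-z_j).
\]
Let $z$ be the current point, with $k:=\dim E_z>d/2$. Put $w_i:=f(\la a_i,z-x\ra)/\Psi(z)$, so that $\sum_iw_i=1$. Let the columns of $G$ be edge vectors forming a basis of $E_z$. By the Cauchy--Binet formula,
\[
\det\bigl((AG)^{\top}\diag(w)AG\bigr)=\sum_{|I|=k}\det\bigl((AG)_I\bigr)^2\prod_{i\in I}w_i\le\frac1{k!}\le\Bigl(\frac ek\Bigr)^k .
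\]
The rows of $G$ indexed by $J$ form an integer matrix $G_J$ of rank $k$, so $\det(G_J^{\top}G_J)\ge1$. Comparing the two determinants, we find $h\in E_z$ with
\begin{equation}\label{eq:detdir}
\|h_J\|_2=1,\qquad \sum_iw_i\la a_i,h\ra^2\le\frac ek<\frac6d .
\end{equation}
Along $h$ we have $(\ln\Psi)''\le\Psi''/\Psi\le24/d$, and hence $\Phi''\le-2/d$.

If $\Phi$ does not increase during a phase, then $\ln\Psi$ grows by at most $13/4$ in that phase. There are at most $p$ phases and $\Psi(x)=m$, so $\Psi\le e^{4p}$ throughout. In particular, $w_i\ge e^{-4p}$. By~\eqref{eq:detdir}, all $|\la a_i,h\ra|$ are then polynomially bounded in $m$, and so is $\Phi'''$ along $h$. Thus Lemma~\ref{lem:descent} applies with $N=(2+m)^{O(1)}$, and repeated use of it completes each phase.

At the final vertex, each row error $u$ satisfies $f(u)\le e^{4p}$. This gives $|u|\le e^2p\le8p$.
\end{proof}

\begin{corollary}\label{cor:det}
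In Theorem~\ref{th:det} one may replace $\Delta(P,A)$ by $\lambda(P,A)$ or by $L(P)\,\herdisc(A)$. If $P$ is a matroid base polytope, one may also replace it by $\beta:=\max_{Q\in\mathcal Q(A)}\disc(Q)$.
\end{corollary}

\begin{proof}
Consider a $k\times k$ minor of $[Ag^1,\dots,Ag^k]$. By Hadamard's inequality, its absolute value is at most $\lambda(P,A)^k$. By multilinearity, as in~\cite{CKMS}, it is a signed sum of at most $L(P)^k$ minors of $A$. Hence $\Delta(P,A)\le2L(P)\,\herdisc(A)$.

In a base polytope, the vectors $g^1,\dots,g^k$ correspond to the edges of a forest on $[n]$. Replace each tree by a path on the same vertices. This is a unimodular change of basis, so the minor changes at most in sign. The paths split into two matchings. Each matching gives a matrix in $\mathcal Q(A)$, with determinant lower bound at most $2\beta$. Laplace expansion along the columns of the first matching bounds the minor by $2^k(2\beta)^k$.
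\end{proof}

For totally unimodular blocks with at most $r$ rows, the edge vectors are circuits, so $L(P)\le r+1$. Thus Corollary~\ref{cor:det} contains the hereditary discrepancy bounds of~\cite[Corollary~3 and Appendix~B]{CKMS}. The next example shows that it is tight.

\begin{theorem}
For every even $L\ge2$ and every $m=2^k\ge2$, there are a $0/1$ polytope $P$ with $L(P)=L$, a point $x\in P$, and a matrix $A$ with $m$ rows and $\herdisc(A)=1$, such that every vertex $y$ has $\|A(x-y)\|_\infty\ge\frac14L\log m$.
\end{theorem}

\begin{proof}
Take a complete binary tree of depth $k$. Give each non-root node $L/2$ coordinates, required to be equal, and require the values of any two siblings to sum to $1$. Then $P$ is a product of segments and $L(P)=L$.

The rows of $A$ are the indicator vectors of the root--leaf paths, listed from left to right. The ones in each column are consecutive, so $A$ is totally unimodular and $\herdisc(A)=1$. Let $x=\frac12\one$. Every vertex $y$ equals $1$ along some root--leaf path, and this row has error $kL/4$.
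\end{proof}

\subsection{Subgaussian bound}

For the cube, the following statement is the subgaussian form of Banaszczyk's theorem~\cite{Ban98,DGLN}, made algorithmic in~\cite{BDGL}. For a matroid, its right-hand side is at most $\exp(16\|A\|_2^2\|\theta\|_2^2)$. We prove existence only.

\begin{theorem}\label{th:subg}
Let $L:=L(P)$ and $\lambda:=\lambda(P,A)$. For every $x\in P$ there is a random vertex $y$ of $F_x$ such that
\[
\E\exp\la\theta,A(y-x)\ra\le\exp\bigl(2L\lambda^2\|\theta\|_2^2\bigr)\qquad\text{for all }\theta\in\R^m .
\]
\end{theorem}

\begin{proof}
The case $\lambda=0$ is trivial, so scale $A$ to have $\lambda=L$. Put $\kappa:=2L^3$ and $\mu:=16L^2$. By compactness and the minimax theorem, it suffices to find, for each finitely supported probability measure $\nu$ on $\R^m$, a vertex $y$ of $F_x$ with
\begin{equation}\label{eq:goal}
\sum_\theta\nu_\theta\exp\bigl(\la\theta,A(y-x)\ra-\kappa\|\theta\|_2^2\bigr)\le1 .
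\end{equation}

For $t\in[0,1]$ and $b\in\R$, let
\[
\Gamma(t,b):=\mu^{-1}\ln(1-t+te^{\mu b})-tb .
\]
This function is nonnegative and concave in $t$. It vanishes if $b=0$ or $t\in\{0,1\}$. For a face $F$ with parallel linear space $E$, and for $z\in F$, define
\[
\phi_F(z,\theta):=\inf\Bigl\{\kappa\|\theta-\eta\|_2^2+\sum_j\Gamma(z_j,b_j):\ \eta\in\R^m,\ b\in A^{\top}\eta+E^\perp\Bigr\}.
\]
Then $0\le\phi_F\le\kappa\|\theta\|_2^2$, and passing to a subface can only lower $\phi_F$. As a concave function of $z$ on a polytope, $\phi_F$ is lower semicontinuous~\cite[Theorem~10.2]{Rock}. Fix $\varepsilon>0$ and put
\[
\Phi_F(z):=\sum_\theta\nu_\theta\exp\bigl(\la\theta,A(z-x)\ra+\phi_F(z,\theta)-\kappa\|\theta\|_2^2\bigr)+\varepsilon\sum_jz_j(1-z_j).
\]
We claim that, if $\dim F\ge1$, then $\Phi_F$ has no minimizer in the relative interior of $F$. Given the claim, we descend from $\Phi_{F_x}(x)\le1+\varepsilon n$ through smaller faces to a vertex. This vertex satisfies~\eqref{eq:goal} up to $\varepsilon n$. There are finitely many vertices, so letting $\varepsilon\to0$ finishes the proof.

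Suppose that $z$ is a minimizer in the relative interior, and fix $\theta$. For $j\notin V_z$ we have $e_j\in E^\perp$, so we may take $b_j=0$. For $j\in V_z$ we have $\Gamma(z_j,b_j)\to\infty$ as $|b_j|\to\infty$. Hence the infimum is attained at some $(\eta,b)$. Put
\[
r_j:=\frac{e^{\mu b_j}-1}{1-z_j+z_je^{\mu b_j}},\qquad u_j:=z_j(1-z_j)r_j .
\]
At $(z_j,b_j)$ the partial derivatives of $\Gamma$ are
\[
\Gamma_t=r_j/\mu-b_j,\qquad \Gamma_{tt}=-r_j^2/\mu,\qquad \Gamma_b=u_j .
\]
Optimality of $(\eta,b)$ gives $u\in E$ and $2\kappa(\theta-\eta)=Au$.

Keep $(\eta,b)$ fixed and move $z$ along $h\in E$. This gives a smooth upper bound $X_\theta$ on the exponent, with equality at $z$. Since $\la b,h\ra=\la\eta,Ah\ra$, its derivatives at $z$ are
\[
X_\theta'=\frac{\la Au,Ah\ra}{2\kappa}+\frac{\la r,h\ra}\mu,\qquad
X_\theta''=-\frac1\mu\sum_jr_j^2h_j^2 .
\]

Let $\Sigma$ be the operator on $E$ with quadratic form $\|Ah\|_2^2$. Let $B:=(I+\Sigma/L)^{-1}$ on $E$, extended by zero on $E^\perp$. Take $h:=B\xi$, where $\xi$ is a standard Gaussian vector. This choice does not depend on $\theta$.

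Each $j\in V_z$ lies in the support of an edge vector $g\in E$. By Cauchy--Schwarz,
\[
1=g_j^2\le B_{jj}\bigl(\|g\|_2^2+\|Ag\|_2^2/L\bigr)\le2LB_{jj}.
\]
So $\E h_j^2=\|Be_j\|_2^2\ge B_{jj}^2\ge1/(4L^2)$. As $r$ is supported on $V_z$, we get $\E X_\theta''\le-\|r\|_2^2/(64L^4)$. On the other hand,
\[
\|B\Sigma u\|_2\le L\|u\|_2\le L\|r\|_2/4,\qquad \|Br\|_2\le\|r\|_2,
\]
and therefore
\[
\E(X_\theta')^2\le\Bigl(\frac{L^2}{32\kappa^2}+\frac2{\mu^2}\Bigr)\|r\|_2^2=\frac{\|r\|_2^2}{64L^4}.
\]
Thus $\E(e^{X_\theta})''\le0$ for every $\theta$. The $\varepsilon$-term has strictly negative expected second derivative. So, along some $h$, a smooth upper bound on $\Phi_F$ that is tight at $z$ has negative second derivative. This contradicts the minimality of $z$.
\end{proof}

Talagrand's comparison theorem (see~\cite{DGLN}) states the following. If $\E e^{\la\theta,Z\ra}\le e^{\sigma^2\|\theta\|_2^2}$ for all $\theta$, then $\E\|Z\|\le O(\sigma)\,\E\|\xi\|$ for every norm, where $\xi$ is a standard Gaussian vector in $\R^m$. With Lemma~\ref{lem:cost}, we conclude that for every norm there is a cost-preserving rounding with error $O(\sqrt L\,\lambda)\cdot\E\|\xi\|$.

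\section{Min-cost degree-bounded bases and unsplittable flow}\label{sec:appl}

In the degree-bounded basis problem we are given a matroid on $[n]$, costs $c$, and sets $X_1,\dots,X_m\subseteq[n]$, with each element in at most $t$ of the sets. We seek a cheap basis whose intersections with the sets obey given upper and lower bounds. For graphic matroids this is the min-cost crossing spanning tree problem.

In the flow problem we are given a list of paths in a directed multigraph, each with at most $D$ arcs. Path $\pi$ has a demand $\rho_\pi>0$ and a cost $c_\pi$, and the chosen paths must form a basis of a matroid on the list. Choosing one path per request corresponds to a partition matroid. A graphic matroid lets us choose a spanning tree of virtual links together with a route for each link.

\subsection{Related work}
Kir\'aly, Lau and Singh~\cite{KLS} find a basis of cost at most the LP value with additive violation $2t-1$. B\'erczi, Liu, Reis and Tarnawski~\cite{BLRT} extend this to nonnegative matrices with $t$ nonzero entries per column, with error $2t$ times the largest entry. Bansal and Nagarajan~\cite{BN} obtain violation $O(\sqrt t\log n)$, and Bansal~\cite{Bansal} combines violation $O(t)$ with concentration. For flows, the partition case of Theorem~\ref{th:flow} is~\cite[Theorem~7]{CKMS}.

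\subsection{Rounding algorithms}

\begin{theorem}
For every point $x$ of the base polytope one can find, in polynomial time, a basis $B$ with $c(B)\le\la c,x\ra$ and
\[
\Bigl||B\cap X_i|-\sum_{j\in X_i}x_j\Bigr|\le O(\sqrt t)\qquad\text{for all }i\in[m].
\]
\end{theorem}

\begin{proof}
The incidence matrix has $\|A\|_2\le\sqrt t$, so $\ell(P,A)\le2\sqrt t$. Apply Theorem~\ref{th:main}.
\end{proof}

The order $\sqrt t$ is optimal. Take a system of $t$ sets with discrepancy $\Omega(\sqrt t)$, such as a Hadamard system. Pair every element with a new dummy element, require one element from each pair, and let $x=\frac12\one$.

For an arc $e$, let $\rho^e_{\max}$ be the largest demand of a listed path through $e$.

\begin{theorem}\label{th:flow}
For every point $x$ of the base polytope one can find, in polynomial time, a basis with indicator vector $y$ such that $\la c,y-x\ra\le0$ and
\[
\Bigl|\sum_{\pi\ni e}\rho_\pi(y_\pi-x_\pi)\Bigr|\le O\bigl(\rho^e_{\max}\sqrt D\bigr)\qquad\text{for every used arc }e.
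\]
\end{theorem}

\begin{proof}
Put $A_{e\pi}:=\rho_\pi/\rho^e_{\max}$ if $e\in\pi$, and $A_{e\pi}:=0$ otherwise. Then $\|A\|_2\le\sqrt D$, and Theorem~\ref{th:main} applies.
\end{proof}

\section{Conclusions and future directions}\label{sec:concl}

\begin{itemize}
\item \textbf{Cancellation along edges.} Is the error $O(\lambda(P,A))$ for every $0/1$ polytope? Corollary~\ref{cor:det} gives this up to a logarithmic factor. For totally unimodular systems, the reduction of~\cite{CKMS} already gives such a bound in terms of circuits, and it can be smaller than $\ell(P,A)$.

The answer is also positive for matroid base polytopes. Within a connected component of the matroid, every $e_i-e_j$ is an edge vector. Subtracting one column from all columns of its component does not change $A(x-y)$, and it makes $\|A\|_2\le\lambda(P,A)$. Theorem~\ref{th:main} then applies.

\item \textbf{A reduction for all matroids.} Can the logarithmic factor in the last assertion of Corollary~\ref{cor:det} be removed? This would say that partition matroids are the hardest case for every matrix, up to a constant.

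\item \textbf{Sampling.} Can the distribution in Theorem~\ref{th:subg} be sampled efficiently? Can it be supported on vertices that satisfy the error bound of Theorem~\ref{th:main}?

\item \textbf{Two-block matrices.} It is conjectured in~\cite{CKMS} that a $0$-$1$ matrix has bounded discrepancy if the ones in each column form at most two consecutive blocks. Hoffman's classical example (see~\cite{Mat}) shows that this is false.

In the complete $k$-ary tree of depth $k$, take a column for each non-root node. Take a row for each root--leaf path, from left to right, and then a row for each set of siblings. Every column consists of one block and one further entry. In any two-coloring, either some set of siblings is monochromatic, or we can follow one color from the root to a leaf. Hence the discrepancy is $k$.
\end{itemize}

\appendix

\section{Running time}\label{app:time}

We check that the algorithms of Theorems~\ref{th:main}, \ref{th:komlos} and~\ref{th:det} are polynomial in the bit model. By the equivalence of optimization and separation~\cite{GLS}, we can in polynomial time compute $E_z$, find where a line leaves $P$, and solve linear programs over $P$ with additional explicit constraints. The last task covers Lemma~\ref{lem:cost} for the maximum norm.

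\paragraph{Directions.}
Each direction $h$ is an approximate minimizer of a rational quadratic form on a subspace. In Theorem~\ref{th:komlos} the form is the Hessian of $\Phi$ on $E'$, normalized by $\|h\|_2$. In Theorem~\ref{th:det} it is the form in~\eqref{eq:detdir}, normalized by $\|h_J\|_2$.

The subspaces are defined by edge vectors and by parts of rows of $A$, so they have bases of polynomial size. The forms have norm at most exponential in the input size; for the Hessian, Cauchy's estimates give $O(n^6)$. The inequalities required of $h$ leave room for a small constant-factor loss. We may therefore round the coefficients of $h$ in such a basis to polynomially many bits, with a bound that does not depend on the current point. The derivative $\varphi'(0)$ in Lemma~\ref{lem:descent} is rational, so its sign is computed exactly.

\paragraph{Size of the iterates.}
The facets of a $0/1$ polytope have integer normals of polynomial size. Hence each step multiplies the common denominator of the current point and the slacks by an integer with polynomially many bits. There are polynomially many steps, so all numbers keep polynomial size.

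\paragraph{Unknown parameters.}
The algorithms use an upper bound on $\ell(P,A)$ or $\Delta(P,A)$. If this parameter is zero, then $Az$ is constant on $P$, and a cheapest vertex will do. Otherwise its logarithm is polynomially bounded in absolute value. We try every power of two in this range and abort the runs that fail or exceed the time bound. Among the outputs of cost at most $\la c,x\ra$, including a cheapest vertex, we return one with the smallest error. This loses at most a factor of two.

\end{document}
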